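\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title[Kernel Projections and $\ell^p$-Cohomology]{Exponential Decay of Kernel Projections and the $\ell^p$-Cohomology of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study square-summable solutions of convolution equations on a word-hyperbolic group. We prove that the orthogonal projection onto the kernel of any matrix over the group algebra has exponentially square-summable coefficients, whether or not there is a spectral gap. This projection therefore lies in the reduced group C$^*$-algebra and is bounded on $\ell^p$ for $p$ near $2$. As a consequence, in every degree in which a hyperbolic group has a positive $\ell^2$-Betti number, its reduced $\ell^p$-cohomology is non-zero for all $p$ in an open interval containing $2$.
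\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A basic problem in the theory of $\ell^p$-cohomology \cite{Gr} is to determine the exponents $p$ for which the reduced cohomology $\overline{H}^n_p$ of a group is non-zero. For hyperbolic groups this problem is tied to curvature pinching \cite{Pa} and to analysis on the boundary \cite{BP}. When $p=2$, von Neumann dimension often proves non-vanishing, for instance from a non-zero Euler characteristic (see \cite{Lu}). Such arguments do not exhibit a cocycle, and they give no information about any other exponent. Thus it is natural to ask whether non-vanishing at $p=2$ persists for $p$ near $2$. The answer is known to be yes when zero is isolated in the spectrum of the Laplacian. To our knowledge, the question has been open for hyperbolic groups without this assumption. We answer it by proving the following result about arbitrary matrices over the group algebra.

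\begin{thm}
\label{main}
Let $G$ be a word-hyperbolic group with word length $|\cdot|$, let $H$ be a subgroup of $G$, and let $B$ be an $l\times k$ matrix over $\mathbb{C}H$. Let $\Pi$ be the orthogonal projection onto the kernel of $B$ in $\ell^2(H)^k$. Then
\begin{enumerate}
\item \label{m1} for each $t>0$ there are $\epsilon,K>0$ such that, for all $\xi\in\ell^2(H)^k$,
\[
\sum_{x\in H}e^{2\epsilon|x|}\|(\xi-\Pi\xi)(x)\|^2\leq K\sum_{x\in H}e^{2t|x|}\|(B\xi)(x)\|^2 .
\]
\end{enumerate}
Consequently,
\begin{enumerate}
\setcounter{enumi}{1}
\item \label{m2} the coefficients of $\Pi$ satisfy $\sum_{h\in H}e^{2\epsilon|h|}\|\Pi_h\|^2<\infty$ for some $\epsilon>0$, and
\item \label{m3} $\Pi$ belongs to $\mathcal{M}_k(C^*_{\mathrm{red}}(H))$ and is bounded on $\ell^p(H)^k$ for all $p$ in an open interval containing $2$.
\end{enumerate}
Moreover, let $X$ be a free $H$-CW complex with finitely many orbits of cells of dimension at most $n+1$. For all $p$ in an open interval containing $2$,
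\begin{enumerate}
\setcounter{enumi}{3}
\item \label{m4} the projection onto the harmonic $n$-cochains is bounded on $\ell^p$, and its range embeds in $\overline{H}^n_p(X)$ as a complemented subspace, and
\item \label{m5} the natural map $\overline{H}^n_p(X)\to\overline{H}^n_2(X)$ has dense range if $p\leq2$, and the natural map $\overline{H}^n_2(X)\to\overline{H}^n_p(X)$ is injective if $p\geq 2$.
\end{enumerate}
\end{thm}

The group $H$ may have torsion and need not be finitely generated. Taking $X$ to be the universal cover of a classifying space for $G$ with finite skeleta gives the promised answer.

\begin{cor}
\label{introcor}
If $G$ is word-hyperbolic and $b^{(2)}_n(G)>0$, then $\overline{H}^n_p(G)\neq0$ for all $p$ in an open interval containing $2$.
\end{cor}

For a non-amenable group, $\overline{H}^1_p$ embeds in $\overline{H}^1_2$ when $1<p<2$ (see \cite{BMV}). Hence a non-elementary hyperbolic group has positive first $\ell^2$-Betti number if and only if its critical exponent $\inf\{p>1\mid \overline{H}^1_p(G)\neq0\}$ is strictly less than $2$.

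Real hyperbolic space shows the limits of Corollary \ref{introcor}. In dimension $m$ and degree $1\leq n\leq m-1$, its reduced cohomology is non-zero precisely when $\frac{m-1}{n}<p<\frac{m-1}{n-1}$ (see \cite{Pa}). The case $m=2n$ shows that the interval must depend on the group. The case $m=3$, $n=1$ shows that vanishing at $p=2$ does not persist. Hyperbolicity cannot be dropped from parts (\ref{m1})--(\ref{m3}) either. Over $\mathbb{Z}^2=\langle x,y\rangle$, the kernel projection of the row $(1-x,\ 1-y)$ is a discontinuous function on the torus.

If zero is isolated in the spectrum of $B^*B$, then parts (\ref{m1})--(\ref{m3}) follow from functional calculus and the method of Combes and Thomas \cite{CT}. This is the setting of the higher Kazhdan projections of Li, Nowak, and Pooya \cite{LNP}. For free groups, parts (\ref{m2}) and (\ref{m3}) can be deduced from the work of Cohn \cite{Co} and Linnell \cite{Li}.

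The closest earlier work is the recent proof of the Strong Atiyah Conjecture for torsion-free hyperbolic groups by Bunina, Miasnikov, and Muliarchyk \cite{BMM}. By a variational argument they construct an auxiliary operator $T$ with the same kernel as $B$. By cutting geodesics they then show that the range projection of $T$ decays faster than any power. This proves that $I-\Pi$ is Murray--von Neumann equivalent to a projection over $C^*_{\mathrm{red}}(H)$, which suffices to compute its trace. Theorem \ref{main} needs two further things. The estimate must hold for $\Pi$ itself. It must also be exponential, because on a group of exponential growth polynomial weights do not give $\ell^p$-summability for any $p<2$.

Our proof uses both tools of \cite{BMM}: Lemmas \ref{existence} and \ref{cutlemma} adapt their Sections 4 and 5. We add two arguments. The first adjoins a small extra row to $T$, so that a solution of $T^*v=u$ can be read off from a range projection. This lets us feed the decay of projections back into the cutting estimate, and truncated weights in the manner of Agmon \cite{Ag} then give exponential decay (see Theorem \ref{technical}). The second applies the variational argument to the smallest space of rows for which the method works. A maximality argument then shows that the original matrix already has the property for which $T$ was constructed (see Theorem \ref{everyoperator}).

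Our proof does not give an effective value of $\epsilon$. We do not know whether the interval in part (\ref{m5}) can be chosen to depend only on $G$. It would also be interesting to know whether non-vanishing of $\overline{H}^n_p(G)$ is an open condition at exponents other than $2$. The argument below uses a trace and does not address this.

\section{Saturated Spaces of Decaying Vectors}
\label{sec:saturated}

This section fixes notation and introduces saturated spaces. We then show that each such space is spanned, in a suitable sense, by a single operator.

Fix a word-hyperbolic group $G$ and let $S_m=\{g\in G\mid |g|=m\}$. For a countable set $J$ let $\cH_J=\ell^2(G;\ell^2(J))$, with standard basis $\delta_{j,x}$. We write $\delta_j=\delta_{j,1}$, and $\cH_k$ when $J=\{1,\ldots,k\}$. Inner products are linear in the second variable. For a bounded operator $A$ between two such spaces, $A(x,y)$ denotes its block at the positions $x,y\in G$. We call $A$ \emph{equivariant} if it commutes with right translations, in which case $A(x,y)=A_{xy^{-1}}$. The \emph{rows} of $A$ are the vectors $u_j=A^*\delta_j$. With the convolution $(a*b)(x)=\sum_y a(xy^{-1})b(y)$, we have
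\[
A^*v=\sum_j u_j*v_j\qquad\text{for } v=(v_j)_j .
\]
The \emph{range projection} of $A$ is the orthogonal projection onto $\overline{\ran A}$.

A \emph{weight} is a non-decreasing function $w:\mathbb{N}\cup\{0\}\to[1,\infty)$ with $w(i+j)\leq w(i)w(j)$. We will use the constant weight $1$ and the weights
\[
q(n)=(1+n)^2,\qquad e_t(n)=e^{tn}.
\]
For a vector $v$ and an equivariant operator $A$ put
\[
\|v\|_w^2=\sum_{x\in G}w(|x|)^2\|v(x)\|^2,\qquad |A|_w^2=\sum_{g\in G}w(|g|)^2\|A_g\|_{\HS}^2,
\]
where infinite values are allowed. Notice that
\begin{equation}
\label{rowsum}
|A|_w^2=|A^*|_w^2=\sum_i\|A\delta_i\|_w^2=\sum_j\|A^*\delta_j\|_w^2 .
\end{equation}

The Haagerup inequality for hyperbolic groups (\cite{dH}, \cite{Jo}; see \cite[Lemma 3.1]{BMM} for this form) provides a constant $C$ such that
\begin{equation}
\label{haagerup}
\max\{\|a*b\|,\|b*a\|\}\leq C(1+m)\|a\|\|b\|
\end{equation}
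for all $a,b\in\ell^2(G)$ with $a$ supported on $S_m$.

\begin{lem}
\label{algebra}
There is a constant $C_0\geq1$, depending only on $G$, such that for all $a,b\in\ell^2(G)$
\[
\max\{\|a*b\|,\|b*a\|\}\leq C_0\|a\|_q\|b\|,
\]
and such that $\|a*b\|_w\leq C_0\|a\|_w\|b\|_w$ whenever $w=q\nu$ for some weight $\nu$.
\end{lem}

\begin{proof}
For the first inequality, sum (\ref{haagerup}) over the spheres and use Cauchy--Schwarz. For the second, $q(i+j)\leq2(q(i)+q(j))$ gives the pointwise bound
\[
w\,|a*b|\leq2\,(w|a|)*(\nu|b|)+2\,(\nu|a|)*(w|b|).
\]
Apply the first inequality to both terms and enlarge $C_0$.
\end{proof}

Taking norms pointwise extends Lemma \ref{algebra} to vectors and operators. Thus any family of blocks with $|A|_q<\infty$ defines a bounded equivariant operator, and for $w=q\nu$
\begin{equation}
\label{opbounds}
\|A\|\leq C_0|A|_q,\qquad \|Av\|_w\leq C_0|A|_w\|v\|_w .
\end{equation}
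Also, if $\gamma$ is scalar-valued and $\|\gamma\|_q<\infty$, then $v\mapsto v*\gamma$ is a norm limit of linear combinations of right translations. Hence it is bounded and commutes with all equivariant operators.

\begin{defn}
Fix $k\in\mathbb{N}$ and $t>0$. Let $\cD_t$ be the Hilbert space of all $u\in\cH_k$ with $\|u\|_{e_t}<\infty$. For a linear subspace $\cV\subseteq\cD_t$, an \emph{operator over $\cV$} is an equivariant operator $T:\cH_k\to\cH_J$, with $J$ countable, such that $|T|_{e_t}<\infty$ and all rows of $T$ lie in $\cV$.

A closed subspace $\cK\subseteq\cD_t$ is \emph{saturated} if $\ran T^*\cap\cD_t\subseteq\cK$ for every operator $T$ over $\cK$. An operator $T$ over $\cK$ \emph{spans} $\cK$ if $\cK\subseteq\ran T^*$.
\end{defn}

No closure of $\ran T^*$ is taken in this definition. The space $\cD_t$ is saturated, and an intersection of saturated spaces is saturated. Hence every subset of $\cD_t$ lies in a smallest saturated space. Another example is $(\ker B)^\perp\cap\cD_t$ for an equivariant $B$. For that example the next lemma is \cite[Proposition 4.3]{BMM}, and we use the same variational idea.

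\begin{lem}
\label{existence}
Every saturated space $\cK$ is spanned by some operator.
\end{lem}

\begin{proof}
Let $\cG$ be the set of all $T^*T$, where $T$ is an operator over $\cK$ with $|T|_{e_t}\leq1$. It is norm bounded by (\ref{opbounds}). If $T$ has rows $u_j$, then
\[
\langle\delta_{i,y},T^*T\delta_{i',y'}\rangle=\sum_j\sum_{x\in G}u_j(i,yx^{-1})\overline{u_j(i',y'x^{-1})}.
\]
The inner sum is a quadratic form in $u_j$ that is bounded for the norm of $\cH_k$. The inclusion $\cK\to\cH_k$ is compact. So the matrix entry equals $\mathrm{Tr}(sL)$, where $L$ is a compact operator on $\cK$ independent of $T$, and $s=\sum_j\langle u_j,\cdot\rangle_{\cK}\,u_j$. As $T$ varies, $s$ runs through all positive operators on $\cK$ of trace at most one. These form a weak$^*$ compact convex set. Therefore $\cG$ is convex and compact in the weak operator topology.

Let $\tau(A)=\sum_{i=1}^k\langle\delta_i,A\delta_i\rangle$ be the usual trace on equivariant operators, and fix $r>0$. The function $A\mapsto\tau(\log(A+r))$ is concave on $\cG$ and continuous for the $L^2(\tau)$-norm. Hence it is weakly upper semicontinuous and attains its maximum at some $A_r$. Differentiating along the segment from $A_r$ to any $A'\in\cG$ gives
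\[
\tau((A_r+r)^{-1}A')\leq\tau((A_r+r)^{-1}A_r)\leq k .
\]
If $A'$ comes from the operator with the single row $u$, the left side is $\langle u,(A_r+r)^{-1}u\rangle$. By Cauchy--Schwarz, $A=A_r$ therefore satisfies
\[
|\langle u,\xi\rangle|^2\leq k\|u\|_{e_t}^2\,\langle\xi,(A+r)\xi\rangle\qquad(u\in\cK,\ \xi\in\cH_k).
\]
The set of $A\in\cG$ satisfying these inequalities is non-empty and compact, and it decreases as $r$ decreases. Let $T^*T$ lie in all of these sets. For $u\in\cK$ the functional $T\xi\mapsto\langle u,\xi\rangle$ is then well defined and bounded, so $u\in\ran T^*$.
\end{proof}

Suppose that $T$ spans $\cK$. For $u\in\cK$ let $R_Tu$ be the unique $v\in\overline{\ran T}$ with $T^*v=u$. By the Closed Graph Theorem, $R_T:\cK\to\cH_J$ is bounded.

\section{Exponential Decay of Range and Kernel Projections}
\label{sec:decay}

Here we prove parts (\ref{m1}) and (\ref{m2}) of Theorem \ref{main}. They rest on the following estimate, whose proof occupies Section \ref{sec:proof}.

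\begin{thm}
\label{technical}
There is a $t_G>0$ with the following property. If $0<t\leq t_G$ and $T$ spans a saturated space $\cK\subseteq\cD_t$, then there are $\epsilon,K>0$ such that
\[
\|R_Tu\|_{qe_\epsilon}\leq K\|u\|_{e_t}\qquad\text{for all }u\in\cK .
\]
\end{thm}

The estimate gives two ways of passing from one spanning operator to another.

\begin{lem}
\label{transfer}
Let $0<t\leq t_G$ and suppose that $T$ spans a saturated space $\cK\subseteq\cD_t$.
\begin{enumerate}
\item[(a)] If the rows of $T$ lie in the $\cD_t$-closure of a linear subspace $\cV\subseteq\cK$, then $\cK$ is spanned by an operator over $\cV$ with finitely many rows.
\item[(b)] If $T$ has finitely many rows and they lie in $\ran S^*$ for some operator $S$ over $\cK$, then $S$ spans $\cK$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u_j$ be the rows of $T$ and let $K$ be as in Theorem \ref{technical}.

For (a), choose $u_j'\in\cV$, all but finitely many equal to zero, with
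\[
\sum_j\|u_j'-u_j\|_{e_t}^2<(C_0K)^{-2}.
\]
Let $T'$ have rows $u'_j$, and let $D$ be the equivariant operator on $\cH_J$ with $D\delta_j=R_T(u_j'-u_j)$. By (\ref{rowsum}) and (\ref{opbounds}), $\|D\|\leq C_0|D|_q<1$. Since $(T')^*=T^*(I+D)$, the operators $(T')^*$ and $T^*$ have the same range. It remains to delete the zero rows of $T'$.

For (b), write $u_j=S^*y_j$. Given $u\in\cK$, let $v=R_Tu$. Each component $v_j$ has finite $q$-norm, so $y_j*v_j$ is square-summable. Hence
\[
u=\sum_ju_j*v_j=S^*\Big(\sum_jy_j*v_j\Big)\in\ran S^*. \qedhere
\]
\end{proof}

We can now dispense with the auxiliary operator of Lemma \ref{existence}.

\begin{thm}
\label{everyoperator}
Let $0<t\leq t_G$ and let $A:\cH_k\to\cH_J$ be equivariant with $|A|_{e_t}<\infty$. Then $A$ spans the smallest saturated space containing its rows. Moreover, if $P$ is the range projection of $A$, there are $\epsilon,K>0$ such that
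\begin{equation}
\label{agmon}
\|P\xi\|_{e_\epsilon}\leq K\|A^*\xi\|_{e_t}\qquad\text{for all }\xi\in\cH_J .
\end{equation}
In particular $|P|_{e_\epsilon}<\infty$.
\end{thm}

\begin{proof}
Let $\cV_0$ be the linear span of the rows of $A$ and let $\cK$ be the smallest saturated space containing $\cV_0$. Call a linear subspace $\cV\subseteq\cK$ \emph{small} if no operator over $\cV$ spans $\cK$. By Lemma \ref{transfer}(a), the closure of a small subspace is small, and so is the union of a chain of small subspaces.

Suppose that $\cV_0$ is small. By Zorn's Lemma it lies in a maximal small subspace $\cV$, which must be closed. We claim that $\cV$ is saturated. Let $S$ be an operator over $\cV$ and let $u\in\ran S^*\cap\cD_t$. Then $u\in\cK$. If $u\notin\cV$, then $\cV+\mathbb{C}u$ is not small. By Lemma \ref{transfer}(a), $\cK$ is then spanned by an operator with finitely many rows $u_i+c_iu$, where $u_i\in\cV$ and $c_i\in\mathbb{C}$. Form $S'$ by adjoining the rows $u_i$ to $S$. This is an operator over $\cV$, and each $u_i+c_iu$ lies in $\ran(S')^*$. By Lemma \ref{transfer}(b), $S'$ spans $\cK$, which is impossible as $\cV$ is small. This proves the claim.

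The minimality of $\cK$ now gives $\cV=\cK$. Thus $\cK$ is small, contrary to Lemma \ref{existence}. We conclude that $\cV_0$ is not small. Since $\cV_0\subseteq\ran A^*$, parts (a) and (b) of Lemma \ref{transfer} show that $A$ spans $\cK$.

If the right side of (\ref{agmon}) is finite, then $A^*\xi\in\cK$ and $P\xi=R_A(A^*\xi)$. So (\ref{agmon}) follows from Theorem \ref{technical}. Taking $\xi=\delta_j$ and using (\ref{rowsum}) gives $|P|_{e_\epsilon}\leq K|A|_{e_t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (\ref{m1}) and (\ref{m2})]
Regard $B$ as a matrix over $\mathbb{C}G$. For small $c>0$, its kernel projection is the strong limit of $(I-cB^*B)^n$, whether it acts on $\ell^2(G)^k$ or on $\ell^2(H)^k$. The two projections therefore have the same coefficients, all supported in $H$. So we may assume that $H=G$. We may also decrease $t$ so that $t\leq t_G$. Now apply Theorem \ref{everyoperator} to $A=B^*$, whose range projection is $I-\Pi$.
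\end{proof}

\section{Proof of Theorem \ref{technical}}
\label{sec:proof}

Write $(x|y)=\frac12(|x|+|y|-|xy^{-1}|)$ for the Gromov product. Apart from (\ref{haagerup}), hyperbolicity enters only through the following statement.

\begin{lem}[{\cite[Lemmas 3.2 and 3.3]{BMM}}]
\label{geometry}
There are constants $a>0$, $B_0$, and $N_0$, and finitely many triples $(E_i,F_i,f_i)$ with $E_i,F_i\subseteq G$ and $f_i:G\to[0,1]$, with the following properties.
\begin{enumerate}
\item[(i)] Each pair $(x,y)$ with $x\neq y$ and $(x|y)=0$ lies in some $E_i\times F_i$.
\item[(ii)] The function $f_i$ is $0$ on $E_i$ and $1$ on $F_i$, and $|f_i(z)-f_i(y)|\leq16e^{-a(z|y)}$.
\item[(iii)] Let $(E,f)$ be $(E_i,f_i)$ or $(F_i,1-f_i)$. There is a partition $G=Z_0\sqcup Z_1$ with $E\subseteq Z_0$ and $f|_{Z_0}=0$ such that $(z|y)\leq B_0$ if $z\in Z_0$ and $f(y)\neq0$, and $(x|z)\leq B_0$ if $x\in E$ and $z\in Z_1$.
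\item[(iv)] Given $g\in G$ and $m\geq0$, at most $N_0$ pairs $(x,z)$ satisfy $xz^{-1}=g$, $(x|z)\leq B_0$, and $|z|=m$. The same holds with $|x|=m$ in place of $|z|=m$.
\end{enumerate}
\end{lem}

Put $t_G=a/2$ and fix $0<t\leq t_G$. The next lemma follows \cite[Section 5]{BMM}, where $w$ is polynomial and $\omega=1$. We need a weight on both sides of each cut, so we include the proof.

\begin{lem}
\label{cutlemma}
Let $T$ be equivariant with $|T|_{e_t}<\infty$ and let $P$ be its range projection. Let $w$ and $\omega$ be weights with $w\leq\kappa e_{t/2}$ and $|P|_w<\infty$. Suppose that
\begin{equation}
\label{domination}
\|P\xi\|_\omega\leq\Lambda\|T^*\xi\|_{e_t}\qquad\text{for all }\xi .
\end{equation}
Put $\sigma(n)=\sum_{j=0}^n\min\{w(j)\omega(n-j),\ \omega(j)w(n-j)\}^2$. Then
\[
\Big(\sum_{g\neq1}\sigma(|g|)\|P_g\|_{\HS}^2\Big)^{1/2}\leq C_1\kappa\Lambda\,|T|_{e_t}(1+|P|_w),
\]
where $C_1$ depends only on $G$ and $t$.
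\end{lem}

\begin{proof}
Fix $(E,f)$ as in Lemma \ref{geometry}(iii), and let $f$ also denote the multiplication operator. Since $PT=T$ and $f$ vanishes on $E$, for $x\in E$ we have
\[
(PfT)(x,y)=\big(P(fT-Tf)\big)(x,y)-(fT-Tf)(x,y).
\]
Define non-negative scalar matrices
\[
U(z,y)=e^{t|y|}|f(z)-f(y)|\,\|T_{zy^{-1}}\|_{\HS},\qquad W(x,z)=w(|x|)\|P_{xz^{-1}}\|_{\HS},
\]
where $x\in E$ and $y,z\in G$. Then
\begin{equation}
\label{entrywise}
w(|x|)\,e^{t|y|}\,\|(PfT)(x,y)\|_{\HS}\leq(WU)(x,y)+w(|x|)U(x,y).
\end{equation}

Let $b(g)=e^{t|g|}\|T_g\|_{\HS}$ and $c(g)=w(|g|)\|P_g\|_{\HS}$, so that $\|b\|=|T|_{e_t}$ and $\|c\|=|P|_w$. If $|z|=m$, then $|y|=|zy^{-1}|-m+2(z|y)$. As $2t\leq a$, property (ii) and the submultiplicativity of $w$ give
\[
U(z,y)\leq16e^{-tm}b(zy^{-1}),\qquad W(x,z)\leq w(m)\,c(xz^{-1}).
\]
For $r\in\{0,1\}$ let $U^r_m$ and $W^r_m$ be the restrictions of $U$ and $W$ to $z\in S_m\cap Z_r$. By (\ref{haagerup}), their operator norms satisfy
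\[
\|U_m^r\|\leq16C(1+m)e^{-tm}\|b\|,\qquad\|W_m^r\|\leq C(1+m)w(m)\|c\|.
\]
By (iii), the matrices $U^0_m$ and $W^1_m$ are supported on pairs with Gromov product at most $B_0$. So (iv) gives
\[
\|U_m^0\|_{\HS}\leq16\sqrt{N_0}\,e^{-tm}\|b\|,\qquad\|W_m^1\|_{\HS}\leq\sqrt{N_0}\,w(m)\|c\|.
\]
Now $WU=\sum_m(W_m^0U_m^0+W_m^1U_m^1)$, and each product has one Hilbert--Schmidt factor. The last term of (\ref{entrywise}) involves only the $U^0_m$, since $E\subseteq Z_0$. Summing over $m$ with $w(m)\leq\kappa e^{tm/2}$, we find that the left side of (\ref{entrywise}) has norm at most
\[
Y:=C_2\kappa\,|T|_{e_t}(1+|P|_w)
\]
in $\ell^2(E\times G)$, where $C_2$ depends only on $G$ and $t$.

Apply (\ref{domination}) to $\xi=fP\delta_{j,x}$, for which $T^*\xi=(PfT)^*\delta_{j,x}$. Squaring, multiplying by $w(|x|)^2$, and summing over $j$ and $x\in E$ yields
\begin{equation}
\label{twosided}
\sum_{x\in E,\ y\in G}w(|x|)^2\omega(|y|)^2\|(PfP)(x,y)\|_{\HS}^2\leq\Lambda^2Y^2 .
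\end{equation}
We also have
\[
P(x,y)=(Pf_iP)(x,y)+\big((P(1-f_i)P)(y,x)\big)^* .
\]
Using (\ref{twosided}) for both $(E_i,f_i)$ and $(F_i,1-f_i)$, we obtain
\[
\sum_{(x,y)\in E_i\times F_i}\min\{w(|x|)\omega(|y|),\ \omega(|x|)w(|y|)\}^2\,\|P_{xy^{-1}}\|^2_{\HS}\leq4\Lambda^2Y^2 .
\]
Finally, let $|g|=n\geq1$ and $0\leq j\leq n$. Splitting a geodesic word for $g$ gives $g=xy^{-1}$ with $|x|=j$ and $|y|=n-j$. This pair lies in some $E_i\times F_i$ by (i), and it determines $g$ and $j$. Summing over $i$ completes the proof.
\end{proof}

\begin{lem}
\label{rapid}
Suppose that $|T|_{e_t}\leq K_0$ and that $\|P\xi\|\leq K_0\|T^*\xi\|_{e_t}$ for all $\xi$, where $P$ is the range projection of $T$. Then $|P|_{q^2}$ is bounded by a constant depending only on $G$, $t$, and $K_0$.
\end{lem}

\begin{proof}
Taking $\xi=\delta_j$ and using (\ref{rowsum}) gives $|P|_1\leq K_0^2$. Apply Lemma \ref{cutlemma} with $\omega=1$ and $w(n)=(1+n)^s$. Here
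\[
\sigma(n)\geq\sum_{0\leq j\leq n/2}(1+j)^{2s}\geq c_s(1+n)^{2s+1}
\]
for some $c_s>0$. So a bound for the exponent $s$ gives a bound for the exponent $s+\frac12$. Eight steps lead from $s=0$ to $s=4$.
\end{proof}

With $\omega=1$ and an exponential weight $w$, Lemma \ref{cutlemma} would lose half of the exponent. We therefore need (\ref{domination}) with $\omega=w$. We obtain it by treating all small one-row enlargements of $T$ at once.

\begin{proof}[Proof of Theorem \ref{technical}]
Write $R=R_T$ and put $K_0=\max\{\|R\|,\,|T|_{e_t}+1\}$. For $u\in\cK$ with $\|u\|_{e_t}\leq1$, let
\[
T_u:\cH_k\to\cH_J\oplus\ell^2(G)
\]
be obtained by adjoining the row $u$ to $T$. Let $P_u$ be its range projection. Suppose that $T_u^*\xi\in\cD_t$. Since $\cK$ is saturated, $u'=T_u^*\xi$ lies in $\cK$. Then $\xi-(Ru',0)$ is in the kernel of $T_u^*$, so
\begin{equation}
\label{lift}
P_u\xi=P_u(RT_u^*\xi,\,0).
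\end{equation}
In particular $\|P_u\xi\|\leq K_0\|T_u^*\xi\|_{e_t}$ for all $\xi$. By Lemma \ref{rapid} there is an $M_0\geq1$ such that $|P_u|_{q^2}\leq M_0$ for all such $u$.

Let $\delta\in\ell^2(G)$ be the point mass at the identity and write
\[
\zeta_u=P_u(0,\delta)=(\alpha_u,\beta_u).
\]
We claim that for every weight of the form $w=q\nu$,
\begin{equation}
\label{recover}
\|\zeta_u\|_w\leq\frac1{2C_0}\quad\Longrightarrow\quad\|Ru\|_w\leq1 .
\end{equation}
Indeed, $(-\alpha_u,\delta-\beta_u)$ lies in the kernel of $T_u^*$, so $T^*\alpha_u=u*(\delta-\beta_u)$. Also $\alpha_u\in\overline{\ran T}$, since $\zeta_u\in\overline{\ran T_u}$. By Lemma \ref{algebra}, the series $\gamma=\sum_{n\geq0}\beta_u^{*n}$ converges in the $w$-norm to a convolution inverse of $\delta-\beta_u$. Right convolution by $\gamma$ commutes with equivariant operators. Hence $\alpha_u*\gamma\in\overline{\ran T}$ and $T^*(\alpha_u*\gamma)=u$. Therefore $Ru=\alpha_u*\gamma$, and
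\[
\|Ru\|_w\leq\|\alpha_u\|_w\sum_{n\geq0}(C_0\|\beta_u\|_w)^n\leq2\|\alpha_u\|_w\leq1 .
\]

By (\ref{lift}), $\|\zeta_u\|\leq K_0\|u\|_{e_t}$. So Cauchy--Schwarz gives
\[
\|\zeta_u\|_q^2\leq\|\zeta_u\|\,\|\zeta_u\|_{q^2}\leq K_0M_0\|u\|_{e_t}.
\]
Fix $\lambda\in(0,1]$ with $K_0M_0\lambda\leq(8C_0)^{-2}$, and let $\mathcal{U}$ be the closed ball of radius $\lambda$ in $\cK$. Then
\begin{equation}
\label{start}
\|\zeta_u\|_q\leq\frac1{8C_0}\quad\text{and}\quad|P_u|_q\leq M_0\qquad(u\in\mathcal{U}).
\end{equation}

For $0<\epsilon\leq\min\{t/4,\log2\}$ and an integer $L\geq0$, define the weight
\[
w_L(n)=q(n)\,e^{\epsilon\min\{n,L\}}.
\]
We have $w_L\leq\kappa e_{t/2}$ with $\kappa$ depending only on $t$. We will show that if $\epsilon$ is small enough, then for every $L$
\begin{equation}
\label{induction}
\|\zeta_u\|_{w_L}\leq\frac1{4C_0}\quad\text{and}\quad|P_u|_{w_L}\leq2M_0\qquad(u\in\mathcal{U}).
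\end{equation}
The case $L=0$ follows from (\ref{start}).

Assume (\ref{induction}) for $L$ and put $w=w_{L+1}$. As $w\leq2w_L$, we have $\|\zeta_u\|_w\leq(2C_0)^{-1}$ and $|P_u|_w\leq4M_0$ for all $u\in\mathcal{U}$. By (\ref{recover}) and homogeneity,
\begin{equation}
\label{weightedR}
\|Ru'\|_w\leq\lambda^{-1}\|u'\|_{e_t}\qquad(u'\in\cK).
\end{equation}
Combining this with (\ref{lift}) and (\ref{opbounds}), we see that each $T_u$ with $u\in\mathcal{U}$ satisfies (\ref{domination}) with $\omega=w$ and $\Lambda=4C_0M_0/\lambda$. For $\omega=w$, submultiplicativity gives $\sigma(n)\geq n\,w(n)^2$. Hence Lemma \ref{cutlemma} yields
\[
\sum_{g\in G}|g|\,w(|g|)^2\|(P_u)_g\|_{\HS}^2\leq M_1,\qquad M_1:=\big(C_1\kappa\Lambda K_0(1+4M_0)\big)^2 .
\]
The constant $M_1$ does not depend on $\epsilon$, $L$, or $u$.

Now $w(n)^2-q(n)^2\leq2\epsilon n\,w(n)^2$ and $\|\zeta_u(g)\|\leq\|(P_u)_g\|_{\HS}$. Together with (\ref{start}), this gives
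\[
\|\zeta_u\|_w^2\leq\frac1{64C_0^2}+2\epsilon M_1,\qquad|P_u|_w^2\leq M_0^2+2\epsilon M_1 .
\]
Choose $\epsilon$ at the outset so that $2\epsilon M_1\leq3/(64C_0^2)$. Then (\ref{induction}) holds for $L+1$.

Thus (\ref{weightedR}) holds with $w=w_L$ for every $L$. Letting $L\to\infty$ proves the theorem with $K=\lambda^{-1}$.
\end{proof}

\section{Reduced $\ell^p$-Cohomology of Hyperbolic Groups}
\label{sec:cohomology}

It remains to pass from exponential decay to the statements about $\ell^p$. Throughout, $H$ is a subgroup of $G$ and $1<p<\infty$. Fix $h>0$ with $|S_m|\leq e^{hm}$ for all $m$. The following is a standard interpolation argument.

\begin{lem}
\label{interpolation}
Let $A$ be an equivariant operator on $\cH_k$ whose coefficients are supported in $H$, and suppose that $|A|_{e_\epsilon}<\infty$. Let $A^{(m)}\in\mathcal{M}_k(\mathbb{C}H)$ be the part of $A$ supported on $S_m$. If $|\frac1p-\frac12|<\frac{\epsilon}{h}$, then $\sum_mA^{(m)}$ converges absolutely in the operator norm on $\ell^p(H)^k$.
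\end{lem}

\begin{proof}
Below, $c$ denotes a constant independent of $m$. The entries of $A^{(m)}$ have $\ell^2$-norm at most $ce^{-\epsilon m}$. By (\ref{haagerup}), the norm of $A^{(m)}$ on $\ell^2$ is at most $c(1+m)e^{-\epsilon m}$. By Cauchy--Schwarz, its norms on $\ell^1$ and $\ell^\infty$ are at most $ce^{hm/2}e^{-\epsilon m}$. The Riesz--Thorin Theorem therefore bounds its norm on $\ell^p$ by
\[
c(1+m)\exp\Big(-\epsilon m+\Big|\frac1p-\frac12\Big|hm\Big),
\]
which is summable in $m$.
\end{proof}

Part (\ref{m3}) of Theorem \ref{main} follows from part (\ref{m2}) and Lemma \ref{interpolation}. The case $p=2$ gives the membership in $\mathcal{M}_k(C^*_{\mathrm{red}}(H))$.

\begin{defn}
Let $X$ be a free $H$-CW complex with finitely many orbits of cells of dimension at most $n+1$. For $j\leq n+1$ let $C^j_p(X)$ be the space of $p$-summable cellular $j$-cochains, and let $d^j$ denote the coboundary map. The \emph{reduced $\ell^p$-cohomology} of $X$ in degree $n$ is
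\[
\overline{H}^n_p(X)=\big(\ker d^n\cap C^n_p(X)\big)\Big/\,\overline{d^{n-1}C^{n-1}_p(X)} .
\]
\end{defn}

Choosing one cell in each orbit identifies $C^j_p(X)$ with $\ell^p(H)^{k_j}$ and the coboundary maps with matrices over $\mathbb{Z}H$. The \emph{harmonic $n$-cochains} form the kernel in $C^n_2(X)$ of
\[
B=\begin{pmatrix}d^n\\(d^{n-1})^*\end{pmatrix}.
\]
They map isomorphically onto $\overline{H}^n_2(X)$, and their von Neumann dimension is $b_n^{(2)}(X;H)$ (see \cite{Lu}).

\begin{proof}[Proof of Theorem \ref{main}, parts (\ref{m4}) and (\ref{m5})]
Let $\Pi$ be the kernel projection of this matrix $B$, let $\epsilon$ be as in part (\ref{m2}), and let $|\frac1p-\frac12|<\frac\epsilon h$. By Lemma \ref{interpolation}, the same series defines $\Pi$ on $C^n_p(X)$ and on $C^n_2(X)$. So the two operators agree on the intersection of these spaces. The identities
\[
\Pi^2=\Pi,\qquad d^n\Pi=0,\qquad\Pi d^{n-1}=0
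\]
hold on finitely supported cochains. By density they hold on $p$-summable cochains.

The last identity shows that $\Pi$ induces a bounded map $\overline{H}^n_p(X)\to\Pi C^n_p(X)$. By the first two, every element of $\Pi C^n_p(X)$ is a cocycle, and sending it to its class is a bounded right inverse of that map. This proves part (\ref{m4}).

Suppose that $p\leq2$. Then $\Pi C^n_p(X)$ contains the image under $\Pi$ of every finitely supported cochain. These images are dense in the harmonic cochains, so $\overline{H}^n_p(X)\to\overline{H}^n_2(X)$ has dense range. Suppose instead that $p\geq2$. A non-zero harmonic cochain is then a non-zero element of $\Pi C^n_p(X)$, so its class in $\overline{H}^n_p(X)$ is non-zero by part (\ref{m4}). This proves part (\ref{m5}).
\end{proof}

If $b^{(2)}_n(X;H)>0$, then $\overline{H}^n_2(X)\neq0$, so Corollary \ref{introcor} follows from part (\ref{m5}). Since the Euler characteristic is the alternating sum of the $\ell^2$-Betti numbers, we also obtain the following.

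\begin{cor}
Let $Y$ be a finite connected CW complex with $\chi(Y)\neq0$ whose fundamental group embeds in a word-hyperbolic group. Then there is a degree $n$ such that the universal cover of $Y$ has non-zero reduced $\ell^p$-cohomology in degree $n$ for all $p$ in an open interval containing $2$.
\end{cor}

\end{document}
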